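\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\SI}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\db}{\partial_{\bar z}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Periodic dimer models on Riemann surfaces and Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dimer partition function on a surface of genus $g$ is a signed sum of $2^{2g}$ Pfaffians indexed by spin structures. We find the scaling limit of each term relative to the sum, for periodically weighted lattices, bipartite or not, on any compact Riemann surface of positive genus. Outside an explicit ordered phase, the terms are proportional to $|\theta|^\nu$, where $\nu\in\{0,1,2\}$ counts the nodes of the spectral curve on the unit torus. We also obtain the limits of the inverse Kasteleyn matrix and of the law of the homology class.
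\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The dimer model gives each perfect matching of a weighted graph a probability proportional to the product of its edge weights. For a planar graph, the partition function is a Pfaffian \cite{Kast}. On a closed oriented surface of genus $g$ it is a combination of $2^{2g}$ Pfaffians \cite{GL,T}. Cimasoni and Reshetikhin \cite{CR} showed that these are indexed by spin structures, and that
\begin{equation}\label{eq:CR}
Z=\frac1{2^g}\sum_{[K]}\Arf(q^K_{D_0})\,\e^K(D_0)\Pf(A^K).
\end{equation}
Here $[K]$ runs over the classes of Kasteleyn orientations, $A^K$ is the Kasteleyn matrix, and $q^K_{D_0}$ and $\e^K(D_0)$ are a quadratic form and a sign attached to $K$ and to a reference configuration $D_0$.

Their motivation was the expectation that dimers discretize free fermions. If so, $A^K$ should approximate the Dirac operator of a spin structure $\xi$. The Pfaffian of that operator is the modulus $|\theta[\xi]|$ of a theta constant, up to a factor independent of $\xi$ \cite{AMV}. Costa-Santos and McCoy \cite{CSM} had observed such theta constants numerically in genus two.

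On the torus, this picture has been confirmed by Fourier analysis \cite{Fe,BdT,KSW} and by the variational method of Dub\'edat \cite{Du}. The results of Kenyon, Sun and Wilson \cite{KSW} cover general periodic lattices. In higher genus the graph must have cone points, and less is known. Cimasoni \cite{Ci} interpreted certain isoradial Kasteleyn matrices as discrete Dirac operators. Berestycki, Laslier and Ray \cite{BLR} proved conformal invariance for Temperleyan graphs. The work closest to ours is that of Basok \cite{Ba}. For a class of t-embedded bipartite graphs with cone angles $4\pi$, he identified the limit of the height function, and obtained the ratios of Pfaffians when the marked surface is generic. These higher genus results all concern bipartite graphs with a special geometry.

In this paper we confirm the picture in every genus for general periodic lattices. No genericity is required of the surface, and the graph need not be bipartite. Our results are as follows.

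\medskip

Let $\G$ be a periodic weighted planar graph which is either bipartite or has no barrier. (Barriers are what makes a graph bipartite in disguise; see Section \ref{ss:lattices}.) As in \cite{KSW}, suppose that its spectral curve misses the unit torus ($\nu=0$), or meets it at one real node ($\nu=1$), or, for bipartite $\G$, meets it at two conjugate nodes ($\nu=2$). Any compact Riemann surface $\SI$ of genus $g\ge1$ can be approximated by surface graphs $\G_n$ glued from large pieces of $\G$. A Kasteleyn orientation $K$ of $\G_n$ defines a spin bundle $\xi^K$ on $\SI$, and the position of the node defines a flat line bundle $\LL_n$. We prove that
\begin{equation}\label{eq:main}
\frac{\Arf(q^K_{D_0})\,\e^K(D_0)\Pf(A_n^K)}{Z_n}
=2^g\,\frac{|\theta[\xi^K\otimes\LL_n]|^\nu}{\sum_\xi|\theta[\xi\otimes\LL_n]|^\nu}+o(1).
\end{equation}
The only exception is an ordered phase with $\nu=0$, which can be recognized on one fundamental domain and in which the limit is $\pm1$. Thus $\nu$ is the number of Majorana fermions that the lattice carries. For $\nu\geq1$, the inverse of $A_n^K$ converges to the Szeg\H o kernel, which inverts the Dirac operator.

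This determines the limit law of the homology class of a random configuration. For $\nu=0$ the class in $H_1(\SI;\Z_2)$ is either deterministic or uniform, in line with predictions for gapped fermions \cite{RG,FMS}. For $\nu=1$ its law is the Fourier transform of $|\theta[\xi]|$. For $\nu=2$ the integral class is a discrete Gaussian. We do not determine the asymptotics of the common factor $Z_n$ itself.

The main difficulty lies at the cone points. There the lattice might select a singular extension of the Dirac operator, or carry a bound state, and no explicit formula is available. We exclude both by positivity. We remove any hypothetical zero modes by a perturbation of finite rank, and analyse the perturbed operator. It turns out that a zero mode would make $Z_n$ negligible compared with a perturbed Pfaffian, and matching theory shows that this is impossible.

Several ingredients are borrowed. Varying a determinant with a flat connection is the method of Quillen \cite{Q}, brought to dimers in \cite{Du} and used in \cite{Ba}. Weighted blow-up estimates are standard in geometric gluing problems. Our use of orthogonal bundles to fix signs is modelled on Atiyah's mod 2 index \cite{At}, and the theta identity of the appendix is the bosonization formula of \cite{AMV}.

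\medskip

Section \ref{s:plane} collects the facts we need about periodic lattices in the plane. Section \ref{s:surface} constructs the graphs $\G_n$ and states the results. The analysis of the perturbed operator is in Section \ref{s:analysis}. Section \ref{s:zero}, the heart of the paper, shows that cones have no zero modes. Section \ref{s:signs} determines the signs of the Pfaffians and finishes the proofs.

\section{Periodic dimer models}\label{s:plane}

\subsection{Lattices and barriers}\label{ss:lattices}

A \emph{lattice} is a connected simple graph $\G$ with piecewise smooth edges, which is the 1-skeleton of a $\Z^2$-invariant cellular decomposition of $\R^2$, together with invariant positive edge weights $w$. We place the origin inside a face. We assume that the finite graph $\G_1=\G/\Z^2$ has a dimer configuration. As in \cite{KSW}, we also assume that no edge is idle: each lies in a dimer configuration of $\G$ invariant under a subgroup of finite index.

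A \emph{barrier} is a set $S$ of pairwise non-adjacent vertices such that the components of $\G\setminus S$ have bounded size, and such that in some dimer configuration exactly one dimer leaves each of them. Contracting these components makes $\G$ bipartite. A triangulation has no barrier, since $\G\setminus S$ is then connected. A count with Euler's formula shows that Fisher lattices have none either.

Throughout the paper, \emph{either $\G$ is bipartite, with colours preserved by $\Z^2$, or $\G$ has no barrier}.

\subsection{The characteristic polynomial}

By \cite[Theorem 3.1]{CR}, the graph $\G$ has a periodic Kasteleyn orientation, that is, one for which each face has an odd number of clockwise edges. Let $A(u,v)=\pm w(uv)$ be the associated real skew-symmetric operator. For $k\in\R^2$, the operator $A(k)=e^{-ik\cdot x}Ae^{ik\cdot x}$ acts on periodic functions and is anti-Hermitian. Its determinant $P(k)$ is a real even function on $\R^2/2\pi\Z^2$. A zero of $P$ is a \emph{node} if the Hessian there is positive definite, and it is \emph{real} if $k\in\pi\Z^2$. We assume that one of the following holds.
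\begin{itemize}
\item[$\nu=0$:] $P$ has no zero.
\item[$\nu=1$:] $P$ has exactly one zero, a real node.
\item[$\nu=2$:] $\G$ is bipartite and $P$ has exactly two zeros, which are nodes $k\neq-k$.
\end{itemize}
For bipartite lattices, this only excludes the weights for which the two zeros merge at a real point \cite{KOS}. For non-bipartite lattices, the first two cases are those conjectured in \cite{KSW} to occur.

Call the model \emph{ordered} if $\nu=0$ and one of the four classes in $H_1(\R^2/\Z^2;\Z_2)$ carries more than half of the partition function of $\G_1$. For example, take the triangular lattice with two vertices per period. Four edges join the two vertices. Give one of them weight $t$, and give all other edges weight $1$. Then $\nu=1$ for $t=3$, and $\nu=0$ otherwise, and the model is ordered for $t>3$ (compare \cite{Sh}).

Fix a linear coordinate $z\colon\R^2\to\C$ preserving area and orientation, in which the Hessian of $P$ at its zeros is a multiple of $|k|^2$. For a linear function $\ell$ on the plane and almost periodic functions $f,f'$ on $\G$, let $J_\ell(f,f')$ be the mean per unit area of
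\[
u\longmapsto\sum_vA(u,v)\,\ell(v-u)\,f(u)f'(v).
\]
This is a symmetric bilinear form. Put $j^*=\nu+1-j$.

\begin{lemma}\label{l:psi}
There are solutions $\psi_1,\dots,\psi_\nu$ of $A\psi=0$ with $\psi_j(v+x)=\chi_j(x)\psi_j(v)$, for unitary characters $\chi_j=\bar\chi_{j^*}$ of $\Z^2$, such that
\begin{equation}\label{eq:J}
J_\ell(\psi_{i^*},\psi_j)=\delta_{ij}\,\db\ell,\qquad J_\ell(\bar\psi_i,\psi_j)=0 .
\end{equation}
The $\psi_j$ and $\bar\psi_j$ form a basis of the sum of the kernels at the zeros of $P$. If $\nu=2$, then $\psi_1$ lives on black vertices and $\psi_2$ on white ones.
\end{lemma}

\begin{proof}
Let $k_0$ be a zero. View $E=\ker A(k_0)$ as a space of solutions, by multiplying by $e^{ik_0\cdot x}$. The matrix $A(k_0)$ is invertible on $E^\perp$, and the compression of $A(k_0+\kappa)$ to $E$ is the form $iJ_\kappa(\bar f,f')+O(|\kappa|^2)$. Taking a Schur complement, $P(k_0+\kappa)$ is a non-zero multiple of the determinant of $J_\kappa$ on $E$, up to $O(|\kappa|^{\dim E+1})$. Hence $\dim E\le2$. This dimension is even, by skew-symmetry if $\nu=1$ and by the block structure if $\nu=2$. So it equals $2$, and the determinant is a non-zero multiple of $|\kappa|^2$.

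If $\nu=1$, the $J_\kappa$ form a pencil of non-degenerate forms on the real plane of real solutions. The annihilator of such a pencil is spanned by a definite tensor $e_1^2+e_2^2$. Put $\psi_1=e_1+ie_2$. If $\nu=2$, let $\psi_1$ and $\bar\psi_2$ be the black and white vectors in $E$. In both cases the vanishing statements in \eqref{eq:J} hold; for $\nu=2$ they follow from the colours and from $\chi_1^2\ne1$. Moreover $|J_\kappa(\psi_{1^*},\psi_1)|^2$ is a multiple of $|\kappa|^2$. So $J_\ell(\psi_{1^*},\psi_1)$ is a multiple of $\db\ell$ or of $\partial_z\ell$. Conjugate the $\psi_j$ if necessary, and rescale.
\end{proof}

\begin{lemma}\label{l:G}
There is a real skew-symmetric kernel $G$ with $AG=GA=1$ and
\begin{equation}\label{eq:G}
G(u,v)=\frac2\pi\re\sum_{j=1}^\nu\frac{\psi_j(u)\psi_{j^*}(v)}{z(u)-z(v)}+O(|u-v|^{-2}).
\end{equation}
If $\nu=0$, then $G$ decays exponentially.
\end{lemma}

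\begin{proof}
Let $G$ be the inverse Fourier transform of $A(k)^{-1}$, which is analytic away from the zeros of $P$. Near a zero, the Schur complement formula writes $A(k_0+\kappa)^{-1}$ as the inverse of the form $iJ_\kappa$, plus a remainder whose derivatives of order $r$ are $O(|\kappa|^{-r})$. By a dyadic decomposition, the remainder contributes $O(|u-v|^{-2})$. By \eqref{eq:J}, the main term inverts the symbols of $\db$ and $\partial_z$. Their fundamental solutions are $1/\pi z$ and $1/\pi\bar z$.
\end{proof}

\subsection{Scaling limits of solutions}

Let $O\subset\R^2$ be open, let $\lambda_n\to\infty$, and let $f_n$ be vector-valued functions on the vertices in $\lambda_nO$. We say that $f_n$ \emph{converges} to the continuous functions $(F_j,\tilde F_j)_{j\le\nu}$ if
\[
f_n(v)-\sum_j\big(F_j(v/\lambda_n)\psi_j(v)+\tilde F_j(v/\lambda_n)\bar\psi_j(v)\big)\longrightarrow0
\]
uniformly for $v/\lambda_n$ in compact sets. For $\nu=0$ this means $f_n\to0$. The limit is recovered from local averages of $f_n$ against the $\psi_j$ and $\bar\psi_j$. So it is unique, and it inherits bounds on $f_n$ up to a constant.

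Let $a$ be a smooth matrix-valued one-form on $O$. Write $A^a$ for any operator obtained by multiplying $A(u,v)$ by matrices of the form $1+\lambda_n^{-1}a_{u/\lambda_n}(v-u)+o(\lambda_n^{-1})$.

\begin{lemma}\label{l:compact}
If $f_n$ is locally bounded and $\lambda_nA^af_n\to0$ locally uniformly, then a subsequence of $f_n$ converges. The limit satisfies
$(\bar\partial+a^{0,1})F_j=0$ and $(\partial+a^{1,0})\tilde F_j=0$.
\end{lemma}

\begin{proof}
Let $\eta$ be smooth with compact support in $O$, and put $\eta_n(v)=\eta(v/\lambda_n)$. Then $h_n=\lambda_nA(\eta_nf_n)$ is bounded and $\eta_nf_n=\lambda_n^{-1}Gh_n$. Insert \eqref{eq:G}. Up to an error $O(\lambda_n^{-1}\log\lambda_n)$, we obtain a combination of the $\psi_j$ and $\bar\psi_j$. Its coefficients are Cauchy transforms, or conjugate Cauchy transforms, of uniformly bounded step functions supported in a fixed compact set. These are bounded and equicontinuous, so a subsequence converges.

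Since $A\psi_{j^*}=0$, summation by parts gives
\[
\frac1{\lambda_n}\sum_u\eta_n\psi_{j^*}A^af_n(u)
=\frac1{\lambda_n^2}\sum_{u,v}A(u,v)\,\psi_{j^*}(u)\,(\eta a-d\eta)(v-u)\,f_n(v)+o(1).
\]
The left side tends to $0$. By \eqref{eq:J}, the right side tends to $\int(\eta\,a(\db)-\db\eta)F_j$. This is the first equation. Testing against $\bar\psi_{j^*}$ gives the second.
\end{proof}

\section{Periodic dimer models on Riemann surfaces}\label{s:surface}

\subsection{Surface graphs modelled on a lattice}

Let $\SI$ be a closed connected surface of genus $g\ge1$, obtained from finitely many triangles in $\R^2$ by gluing their sides in pairs by translations. The corners of the triangles become the \emph{cone points}. Each has an angle $2\pi m$, and we call $m\ge1$ its \emph{order}. Let $\SI^\circ$ be the complement of the cone points. The coordinate $z$ makes $\SI$ a Riemann surface, with local coordinate $z^{1/m}$ at a cone point. Every compact Riemann surface of positive genus arises in this way: triangulate the flat metric of a holomorphic one-form.

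Let $\SI_n$ be glued in the same pattern from triangles with corners in $\Z^2$, whose side vectors divided by $n$ converge to those of $\SI$. Such triangles exist, because the side vectors are only subject to linear equations with integer coefficients. Then $\SI_n$ is a cover of $\R^2/\Z^2$ branched over the origin. Let $\G_n\subset\SI_n$ be the preimage of $\G_1$, with the lifted weights. It has a dimer configuration, lifted from $\G_1$. Let $Z_n$ be its partition function.

Fix piecewise smooth homeomorphisms $\pi_n\colon\SI_n\to\SI$ respecting the cone points, with $n\,d\pi_n\to1$ uniformly. For instance, $\pi_n$ may be affine on each triangle. We use them to identify homology groups and to compare points.

\subsection{Kasteleyn orientations and spin bundles}

We use the following from \cite[Sections 3--5]{CR}. The classes of Kasteleyn orientations of $\G_n$ form an affine $H^1(\SI;\Z_2)$-space. A dimer configuration $D_0$ gives an affine isomorphism $K\mapsto q^K=q^K_{D_0}$ onto the quadratic forms on $H_1(\SI;\Z_2)$. Let $\Delta(D_0,D)$ be the class of the symmetric difference of two configurations. Replacing $D_0$ by $D$ adds to $q^K$ the intersection with $\Delta(D_0,D)$. The term of $D$ in $p_n(K):=\e^K(D_0)\Pf(A_n^K)$ is $(-1)^{q^K(\Delta(D_0,D))}w(D)$. So if $Z_{n,\beta}$ is the weight of the configurations with $\Delta(D_0,D)=\beta$, then
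\begin{equation}\label{eq:Fourier}
p_n(K)=\sum_\beta(-1)^{q^K(\beta)}Z_{n,\beta},\qquad Z_{n,\beta}=4^{-g}\sum_{[K]}(-1)^{q^K(\beta)}p_n(K).
\end{equation}
Finally $\Arf(q)=2^{-g}\sum_\beta(-1)^{q(\beta)}=\pm1$, and adding to $q$ the intersection with $\beta$ multiplies $\Arf(q)$ by $(-1)^{q(\beta)}$.

The orientation lifted from $\G_1$ is Kasteleyn except at the cone points of even order. A Kasteleyn orientation $K$ therefore differs from it by a system of signs on $\SI^\circ$, with monodromy $(-1)^{m-1}$ around a cone point of order $m$. Consider the multivalued functions $F$ with these signs as multipliers. The expressions $F\sqrt{dz}$ are the sections of a spin bundle $\xi^K$ on $\SI$, and $K\mapsto\xi^K$ is an affine isomorphism.

A loop $\gamma$ in $\SI_n$ has a period $\oint_\gamma dx\in\Z^2$. Let $\LL_n$ be the flat line bundle whose sections have multiplier $\bar\chi_1(\oint_\gamma dx)$ along $\gamma$. Put $\MM_1=\xi^K\otimes\LL_n$ and, if $\nu=2$, put $\MM_2=\xi^K\otimes\LL_n^{-1}$. For $\nu=1$ the bundle $\MM_1$ is again a spin bundle.

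A \emph{chart} is a small disc in $\SI^\circ$, with an identification of the corresponding part of $\G_n$ with a part of $\G$, and with signs at the vertices that turn $A^K_n$ into $A$. Two charts differ by a translation in $\Z^2$ and a global sign. Hence the coefficient of $\psi_j$ transforms as a section of $\MM_j$, and each chart gives a local frame of $\MM_j$.

\subsection{Theta constants}

Fix a symplectic basis $\mathsf a_i,\mathsf b_i$ of $H_1(\SI;\Z)$. Let $\omega=(\omega_1,\dots,\omega_g)$ be the normalized holomorphic forms and $\Omega$ the period matrix. For $c=(c',c'')\in\C^{2g}$ put
\[
\theta[c](\zeta)=\sum_{k\in\Z^g}\exp\big(\pi i(k+c')\cdot\Omega(k+c')+2\pi i(k+c')\cdot(\zeta+c'')\big),\qquad\theta[c]=\theta[c](0).
\]
We recall from \cite[Chapters I and II]{Fay} the following facts. Twist Riemann's spin bundle by the multipliers $e^{2\pi ic_i'}$ along $\mathsf a_i$ and $e^{-2\pi ic''_i}$ along $\mathsf b_i$. Every line bundle $\MM$ of degree $g-1$ is obtained from a real $c$, unique modulo integers, and we write $|\theta[\MM]|=|\theta[c]|$. For any $c$, the twisted bundle has no holomorphic section if and only if $\theta[c]\ne0$. In that case, it has a unique section $S(\cdot,y)$ with a simple pole of residue one at $y$, the \emph{Szeg\H o kernel}. In a flat chart,
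\begin{equation}\label{eq:Szego}
S(x,y)=\frac1{z(x)-z(y)}+s(y)+O(x-y),\qquad s\,dz=\omega\cdot\nabla_\zeta\log\theta[c](\zeta)\big|_{\zeta=0}.
\end{equation}
A spin bundle $\xi$ has a quadratic form $q_\xi$, and $\theta[\xi]=0$ when $\Arf(q_\xi)=-1$ \cite{At,Joh}.

\subsection{Statement of the results}

Put $\vartheta_n(K)=|\theta[\xi^K\otimes\LL_n]|^\nu$, understood to be $1$ if $\nu=0$. By \eqref{eq:sumtheta} below, $\sum_{[K]}\vartheta_n(K)$ is bounded away from zero.

\begin{thm}\label{t:main}
If the model is not ordered, then uniformly in $K$,
\[
\frac{\Arf(q^K_{D_0})\,\e^K(D_0)\Pf(A_n^K)}{Z_n}=\frac{2^g\,\vartheta_n(K)}{\sum_{[K']}\vartheta_n(K')}+o(1).
\]
\end{thm}

If $\nu=2$, orient the dimers from white to black. The weights $A(u,v)G(v,u)$ of the edges sum to one at each vertex. Lifted to $\G_n$, they define a real 1-chain $\bar D$ with the same boundary as any dimer configuration $D$. The class $h(D)=[D-\bar D]$ lies in a fixed coset $H_n$ of $H_1(\SI;\Z)$ in $H_1(\SI;\R)$. For $h\in H_1(\SI;\R)$, let $|h|^2=\overline{\int_h\omega}\cdot(\im\Omega)^{-1}\int_h\omega$ be the square of its Hodge norm.

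\begin{thm}\label{t:homology}
Let $D$ be a random dimer configuration of $\G_n$, and let $n\to\infty$.
\begin{enumerate}
\item[(i)] If the model is ordered, one value of $\Delta(D_0,D)$ has probability $1-o(1)$.
\item[(ii)] If $\nu=0$ and the model is not ordered, each value of $\Delta(D_0,D)$ has probability $4^{-g}+o(1)$.
\item[(iii)] If $\nu=1$, then for large $n$ one can choose $D_0$ so that $q^K_{D_0}$ is the quadratic form of $\xi^K\otimes\LL_n$ for all $K$. For this choice,
\[
\Prob(\Delta(D_0,D)=\beta)\longrightarrow\frac{\sum_\xi(-1)^{q_\xi(\beta)}|\theta[\xi]|}{2^g\sum_\xi|\theta[\xi]|}.
\]
\item[(iv)] If $\nu=2$, the total variation distance between the law of $h(D)$ and the law on $H_n$ proportional to $e^{-\pi|h|^2/2}$ tends to zero.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:Szego}
Let $\nu\ge1$ and let $K=K_n$ be such that $\vartheta_n(K)$ stays bounded away from zero. Then $A_n^K$ is invertible for large $n$. If $\pi_n(u_n)$ and $\pi_n(v_n)$ tend to distinct points $x,y\in\SI^\circ$, then, in charts at $x$ and $y$,
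\[
n\,(A_n^K)^{-1}(u_n,v_n)=\frac2\pi\re\sum_{j=1}^\nu\psi_j(u_n)\psi_{j^*}(v_n)S_j(x,y)+o(1),
\]
where $S_j$ is the Szeg\H o kernel of $\MM_j$.
\end{thm}

The proofs occupy the rest of the paper. It is enough to give them along subsequences. We therefore label orientations by $\xi^K$, and assume that the transition constants between charts converge. From now on $\MM_j$ and $\vartheta(K)$ denote the limits, and $c_j\in\R^{2g}$ is a characteristic of $\MM_j$.

\section{From Kasteleyn matrices to Dirac operators}\label{s:analysis}

\subsection{Zero modes of a cone}

Let $C_m$ be the preimage of $\G$ in the $m$-fold cover of $\R^2$ branched at the origin. It is a plane graph. We give it the lifted orientation, reversed on the edges crossing a dual ray from the apex if $m$ is even. This orientation is Kasteleyn, and we call its operator $A_m$. We choose representatives $K$ which agree with it near each cone point of $\SI_n$.

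Let $\rho(v)$ be one plus the distance from $v$ to the apex, or on $\SI_n$ to the nearest cone point. Set
\[
\|f\|=\sup\rho^{1/2}|f|,\qquad\|f\|'=\sup\rho^{3/2}|f|.
\]
The space $N_m$ of \emph{zero modes} consists of the real solutions of $A_mf=0$ with $\|f\|<\infty$.

The choice of exponent is explained as follows. A holomorphic function $F$ on a punctured neighbourhood of the apex, with multiplier $(-1)^{m-1}$, is a series in the powers
\begin{equation}\label{eq:powers}
z^{-\frac12+\frac{2k+1}{2m}},\qquad k\in\Z.
\end{equation}
None of the exponents equals $-1/2$. So a bound $|F|\le C|z|^{-1/2}$ on the whole punctured cone forces $F=0$. The same bound near the apex leaves only the terms with $k\ge0$, which means that $F\sqrt{dz}$ is holomorphic there.

\begin{lemma}\label{l:neck}
Let $v_n\in C_m$ with $\rho(v_n)\to\infty$, and let $t_n\to\infty$. Suppose that on the region $t_n^{-1}\le\rho/\rho(v_n)\le t_n$ we have $\rho^{1/2}|f_n|\le1$, and $\rho^{3/2}A_mf_n\to0$ uniformly. Then $\rho(v_n)^{1/2}f_n(v_n)\to0$.
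\end{lemma}

\begin{proof}
Apply Lemma \ref{l:compact} to $\lambda_n^{1/2}f_n$, with $\lambda_n=\rho(v_n)$. For any limit, the $F_j$ and the conjugates of the $\tilde F_j$ are holomorphic on the punctured cone. They have multiplier $(-1)^{m-1}$ and are $O(|z|^{-1/2})$, so they vanish.
\end{proof}

Suppose that restriction to a finite set $U\subset C_m$ is an isomorphism $N_m\to\R^U$, and that $U$ is partitioned into pairs. The skew-symmetric matrix $V$ with entries $\pm1$ on these pairs, and $0$ elsewhere, will be called a \emph{regulator}. If $N_m=0$, then $V=0$.

\begin{lemma}\label{l:cone}
\begin{enumerate}
\item[(i)] On $\G=C_1$, we have $\|f\|\le C\|Af\|'$ whenever $\|f\|<\infty$. In particular $N_1=0$.
\item[(ii)] The dimension of $N_m$ is finite and even, so regulators exist.
\item[(iii)] If $V$ is a regulator, $(A_m+V)f=0$ and $\|f\|<\infty$, then $f=0$.
\end{enumerate}
\end{lemma}

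\begin{proof}
(i) Let $\eta_R$ be a cutoff at scale $R$, and write $\eta_Rf=GA(\eta_Rf)$. Since $|G(u,v)|\le C/(1+|u-v|)$, the commutator of $A$ and $\eta_R$ contributes $O(R^{-1/2})$ at a fixed vertex. So $f=GAf$. We conclude because $\sum_v(1+|u-v|)^{-1}\rho(v)^{-3/2}\le C\rho(u)^{-1/2}$.

(ii) By Lemma \ref{l:neck}, $\rho^{1/2}f$ tends to zero at infinity, uniformly on the unit ball of $N_m$. So restriction to some finite set is injective. Now view zero modes on the universal cover of $\R^2\setminus\{0\}$. They solve the lifted equation and satisfy $f\circ\tau^m=(-1)^{m-1}f$, where $\tau$ is the deck transformation. Thus $\tau$ acts on $N_m$. This relation excludes the eigenvalue $-1$, and (i) excludes the eigenvalue $1$. So $\tau$ has no real eigenvalue, and the dimension is even.

(iii) Let $\varphi\in N_m$. The sum of $\varphi A_mf+fA_m\varphi$ over a ball of radius $R$ reduces to $O(R)$ boundary terms, each of size $o(1/R)$. Hence $\sum\varphi\,Vf=0$ for all $\varphi\in N_m$. This gives $Vf=0$. So $f$ is a zero mode vanishing on $U$, and $f=0$.
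\end{proof}

For the rest of this section we fix a regulator at each cone point of $\SI_n$, independent of $n$, and write $V$ for their sum.

\subsection{Uniform invertibility}

Let $E$ be a smooth complex vector bundle on $\SI$, with a connection $\nabla$ that is flat near the cone points. Let $A_n^\nabla$ be obtained by multiplying $A^K_n(u,v)$ by the parallel transport from $v$ to $u$ along the image of the edge. In a chart and a frame where $\nabla=d+a$, this is an operator $A^a$ as in Lemma \ref{l:compact}. The regulator acts through parallel frames near the cone points.

Call $\nabla$ \emph{nonsingular} if for all $j\leq\nu$ the operators $\nabla^{0,1}$ on $\MM_j\otimes E$ and $\nabla^{1,0}$ on $\bar\MM_j\otimes E$ are injective. If $\nu=0$, every connection is nonsingular.

\begin{prop}\label{p:invert}
Let $\nabla$ range over a compact family of nonsingular connections on $E$ which agree near the cone points. Then there is a constant $C$ such that, for large $n$,
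\[
\|f\|\le C\|(A_n^\nabla+V)f\|'.
\]
In particular $A_n^\nabla+V$ is invertible.
\end{prop}

\begin{proof}
Otherwise there are $\nabla_n\to\nabla$ and $f_n$ with $\|f_n\|=1$ and $\|(A_n^{\nabla_n}+V)f_n\|'\to0$. Let the norm of $f_n$ be attained at $v_n$. Along a subsequence, one of three cases occurs.

1. The sequence $\rho(v_n)$ is bounded. A pointwise limit of $f_n$ on a cone is then a non-zero solution of $(A_m+V)f=0$ with $\|f\|\le1$. This contradicts Lemma \ref{l:cone}(iii).

2. We have $\rho(v_n)\to\infty$ and $\rho(v_n)/n\to0$. This contradicts Lemma \ref{l:neck}.

3. The ratio $\rho(v_n)/n$ is bounded below. By Lemma \ref{l:compact}, a subsequence of $n^{1/2}f_n$ has a non-zero limit on $\SI^\circ$. Its components are annihilated by $\nabla^{0,1}$ and $\nabla^{1,0}$, and are $O(|z|^{-1/2})$ at the cone points. By \eqref{eq:powers} they extend across these points, so $\nabla$ is singular.
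\end{proof}

\subsection{The inverse matrix}

Choose closed one-forms $a_c$, depending linearly on $c\in\C^{2g}$ and vanishing near the cone points, with periods $2\pi ic'_i$ along $\mathsf a_i$ and $-2\pi ic_i''$ along $\mathsf b_i$. We take them purely imaginary for real $c$. Write $A_n^c$ for the operator twisted by $d+a_c$, so that
\[
A_n^c(u,v)=A_n^K(u,v)\exp\int_u^va_c .
\]
For $c\in\{0,\frac12\}^{2g}$, diagonal conjugations turn the matrices $A^c_n+V$ into the matrices $A_n^{K'}+V$ of the $2^{2g}$ classes $[K']$. Define the entire functions
\begin{equation}\label{eq:Theta}
\Theta_j(c)=e^{-4\pi i\,c_j''\cdot c'}\;\theta[c_j+c]\;\overline{\theta[c_j-\bar c]},\qquad\Theta=\prod_{j=1}^\nu\Theta_j .
\end{equation}
The connection $d+a_c$ is nonsingular exactly when $\Theta(c)\neq0$. At the half-integer point corresponding to $K'$ we have $|\Theta(c)|=\vartheta(K')^2$. Indeed, $|\theta[-c]|=|\theta[c]|$ for real $c$, and $c_2\equiv-c_1$ modulo integers if $\nu=2$.

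In a chart, conjugating by $\exp\int a_c$ turns $A_n^c$ into $A$. We express the next statement in this gauge. Let $S_j$ be the Szeg\H o kernel with characteristic $c_j+c$, and let $\tilde S_j$ be the conjugate of the one with characteristic $c_j-\bar c$. Let $s_j$ and $\tilde s_j$ be their regular parts, as in \eqref{eq:Szego}.

\begin{prop}\label{p:inverse}
Let $\Theta(c)\ne0$ and $\pi_n(v_n)\to y\in\SI^\circ$. Put $g_n=(A^c_n+V)^{-1}(\cdot,v_n)$. If $\pi_n(u_n)\to x\in\SI^\circ\setminus\{y\}$, then
\[
n\,g_n(u_n)=\frac1\pi\sum_j\Big(\psi_j(u_n)\psi_{j^*}(v_n)S_j(x,y)+\bar\psi_j(u_n)\bar\psi_{j^*}(v_n)\tilde S_j(x,y)\Big)+o(1).
\]
If $\pi_n(u_n)\to y$, the same formula holds for $n\big(g_n(u_n)-G(u_n,v_n)\big)$, with $s_j(y)$ and $\tilde s_j(y)$ in place of $S_j(x,y)$ and $\tilde S_j(x,y)$. The errors are locally uniform in $c$ and $y$.
\end{prop}

\begin{proof}
Let $\eta$ be a cutoff supported in a chart and equal to $1$ near $y$. Write $g_n=\eta\,G(\cdot,v_n)+h_n$. Then $(A_n^c+V)h_n$ is $O(n^{-2})$, and is supported where $\eta$ is not constant. Proposition \ref{p:invert} gives
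\[
n|h_n|\le C(\rho/n)^{-1/2}.
\]
Pass to a subsequence along which the $\psi_j(v_n)$ converge. By Lemma \ref{l:compact}, we may assume that $ng_n$ converges on $\SI^\circ\setminus\{y\}$ and that $nh_n$ converges near $y$. The component $F_j$ of the first limit is a holomorphic section with characteristic $c_j+c$. It extends across the cone points by \eqref{eq:powers}. By \eqref{eq:G}, it has a simple pole at $y$ with residue $\lim\psi_{j^*}(v_n)/\pi$. So it is this multiple of $S_j(\cdot,y)$, and the limit of $nh_n$ is its regular part. The components $\tilde F_j$ are treated in the same way. The argument applies to convergent sequences of parameters $c$, which gives the uniformity.
\end{proof}

\subsection{The determinant}

If $\nu=2$, let $B_n^c$ be the block of $A_n^c$ with white rows and black columns.

\begin{prop}\label{p:det}
There are non-zero constants $d_n$ and $d_n'$ such that the following limits hold locally uniformly on $\C^{2g}$.
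\begin{enumerate}
\item[(i)] $\det(A_n^c+V)/d_n\to\Theta(c)$.
\item[(ii)] If $V\ne0$, then $\det(A_n^c)/d_n\to0$.
\item[(iii)] If $V=0$ and $\nu=2$, then $\exp(-\int_{\bar D}a_c)\det(B_n^c)/d'_n\to\Theta_1(c)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\Theta(c)\neq0$, and vary $c$ in a direction $\dot c$. With $\dot a=a_{\dot c}$, the derivative of $\log\det(A_n^c+V)$ is
\begin{equation}\label{eq:var}
\sum_{u,v}A_n^c(u,v)\,(A_n^c+V)^{-1}(v,u)\int_u^v\dot a .
\end{equation}
Only edges away from the cone points contribute, and each term can be computed in a chart. Split the inverse into $G$ and a remainder. Since $A(u,v)G(v,u)$ is symmetric, the contribution of $G$ cancels edge by edge. The remainder is given by Proposition \ref{p:inverse}, and it yields a Riemann sum. By \eqref{eq:J}, the sum \eqref{eq:var} therefore converges, locally uniformly, to
\[
\frac1\pi\sum_j\int_\SI\big(\dot a(\db)\,s_j+\dot a(\partial_z)\,\tilde s_j\big)\,d\,\mathrm{Area}.
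\]
Take $c$ and $\dot c$ real. The term with $s_j$ equals $-\frac1{2\pi i}\int s_j\,dz\wedge\dot a$. By \eqref{eq:Szego} and Riemann's bilinear relations, this is
\[
(\dot c''+\Omega\dot c')\cdot\nabla_\zeta\log\theta[c_j+c](\zeta)\big|_{\zeta=0}
=\partial_{\dot c}\log\theta[c_j+c]-2\pi i\,(c_j''+c'')\cdot\dot c' .
\]
The equality follows by differentiating the theta series. The term with $\tilde s_j$ is the conjugate of this expression with $(c,\dot c)$ replaced by $(-c,-\dot c)$. The two terms add up to $\partial_{\dot c}\log\Theta_j$.

Fix a real $c^0$ with $\Theta(c^0)\neq0$, and let $d_n=\det(A_n^{c^0}+V)/\Theta(c^0)$. The set $\{\Theta\ne0\}$ is connected, and the logarithmic derivatives are locally bounded on it. So the entire functions $\det(A_n^c+V)/d_n$ are locally bounded there. They are then locally bounded everywhere, by the maximum principle on small discs whose boundary avoids $\{\Theta=0\}$. Any limit agrees with $\Theta$ at the real points near $c^0$, hence everywhere.

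(ii) Let $\Theta(c)\ne0$. Let $X_n$ be the restriction of $(A_n^c+V)^{-1}$ to the support $U$ of $V$. It is bounded by Proposition \ref{p:invert}, and
\[
\det A_n^c=\det(A_n^c+V)\det(1-X_nV).
\]
Take a zero mode $\varphi\ne0$ at one of the cone points, and put $f_n=(A_n^c+V)^{-1}V\varphi$. Then $\|f_n\|$ is bounded. Near that cone point, any limit $f$ solves $(A_m+V)f=V\varphi$, and so does $\varphi$. By Lemma \ref{l:cone}(iii), $f_n$ tends to $\varphi$ there, and to $0$ near the other cone points. So $(1-X_nV)\varphi|_U\to0$ while $\varphi|_U\ne0$, and $\det(1-X_nV)\to0$. This holds locally uniformly on $\{\Theta\neq0\}$, and the maximum principle finishes the proof.

(iii) The derivative of $\log\det B_n^c$ is the part of \eqref{eq:var} with $u$ white. Now $G$ contributes $\int_{\bar D}\dot a$, and the remainder contributes the terms with $j=1$. The rest of the argument is as in (i).
\end{proof}

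\section{Cones have no zero modes}\label{s:zero}

\begin{thm}\label{t:zero}
We have $N_m=0$ for every $m$.
\end{thm}

We use an auxiliary surface. Take $m\geq2$ copies of a square-tiled torus, slit them along the same lattice segment, and glue them cyclically. The resulting surface $\SI$ has two cone points of order $m$, and all other cone points have order one. Let $\SI_n$ be $\SI$ dilated by $n$. We put the same regulator at both points of order $m$.

\begin{prop}\label{p:bound}
The regulator can be chosen so that $|\Pf(A_n^K+V)|\le CZ_n$ for all $K$ and all large $n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:zero}]
Suppose that $N_m\ne0$, so that $V\ne0$. By Proposition \ref{p:det}(ii), all the Pfaffians $\Pf(A_n^K)$ are $o(|d_n|^{1/2})$. By \eqref{eq:CR}, so is $Z_n$. On the other hand, choose $K$ with $\vartheta(K)\ne0$. By Proposition \ref{p:det}(i), $|\Pf(A_n^K+V)|$ is of order $|d_n|^{1/2}$. This contradicts Proposition \ref{p:bound}.
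\end{proof}

It remains to prove Proposition \ref{p:bound}. Expanding the Pfaffian in the entries of $V$ gives
\begin{equation}\label{eq:expand}
|\Pf(A_n^K+V)|\le\sum_{U'}Z(\G_n\setminus U'),
\end{equation}
where $U'$ runs over the unions of pairs of $V$. We bound each term by $CZ_n$, separately for the two kinds of lattices.

\subsection{Bipartite lattices}

Here $N_m$ is the direct sum of the spaces of black and of white zero modes. For a zero mode $f$ of one colour, let $Y(f)$ be the subgraph of $C_m$ formed by the edges that meet its support.

\begin{lemma}\label{l:surround}
Each component of $Y(f)$ is infinite and contains a cycle surrounding the apex.
\end{lemma}

\begin{proof}
The restriction of $f$ to a component is again a zero mode, so we may assume that $Y(f)$ is connected.

Suppose it is finite. Let $D_0$ be a lifted dimer configuration, and let $W$ be a finite union of its dimers containing the support of $f$. Any dimer configuration of $W$ extends by $D_0$ to $C_m$. So its composition cycles with $D_0$ enclose an even number of vertices. By Kasteleyn's argument, all terms of $\Pf(A_m|_W)$ have the same sign. Thus $A_m|_W$ is invertible and $f=0$, a contradiction.

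Suppose now that no cycle of $Y(f)$ surrounds the apex. Then the polar angle $\phi$ has a single-valued branch on $Y(f)$. After changing signs, $f$ solves the equation lifted from $\G$. For real $t$, define a function on $\G$ by
\[
f_t(v)=\sum_{\tilde v}e^{it\phi(\tilde v)}f(\tilde v),
\]
the sum being over the at most $m$ lifts of $v$ in $Y(f)$. Then $\|f_t\|<\infty$ and
\[
\sum_vA(u,v)\,e^{-it\phi_{uv}}f_t(v)=0,
\]
where $\phi_{uv}=O(1/\rho)$ is the angle swept by the edge. Hence $\|Af_t\|'\le C|t|\,\|f_t\|$. By Lemma \ref{l:cone}(i), $f_t=0$ for all small $t$. Different lifts of a vertex have different angles, so $f=0$, a contradiction.
\end{proof}

Let $f$ and $f'$ be non-zero black and white zero modes. Then $Y(f)$ and $Y(f')$ meet. Otherwise their surrounding cycles would be nested, and the component of the inner one could not be infinite. A common vertex lies in one of the two supports and is adjacent to the other. So there is an edge on whose ends $f$ and $f'$ are both non-zero.

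Choose such an edge, restrict to the zero modes vanishing at its ends, and repeat. Each step lowers the dimension by one for each colour. We stop when no zero mode of one of the colours is left. We then complete the ends of the chosen edges to a set $U$ with $N_m\cong\R^U$, using vertices of the other colour. Their number is even by Lemma \ref{l:cone}(ii), and we pair them arbitrarily.

Each pair of this regulator is either an edge or a pair of vertices of one fixed colour, the same at both cone points. If $U'$ contains a pair of the second kind, then $\G_n\setminus U'$ has unequal colour classes, and $Z(\G_n\setminus U')=0$. Otherwise $U'$ is a union of disjoint edges. Adding them as dimers gives $Z(\G_n\setminus U')\le CZ_n$. This proves Proposition \ref{p:bound} for bipartite lattices.

\subsection{Lattices without a barrier}

Recall that an \emph{augmenting path} for a matching is a finite alternating path joining two uncovered vertices.

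\begin{lemma}\label{l:augment}
Suppose that $\G$ has no barrier. Let $U\subset C_m$ be finite with $|U|\ge2$, and let $M$ be a dimer configuration of $C_m\setminus U$. Then $M$ has an augmenting path in $C_m$.
\end{lemma}

\begin{proof}
Suppose not. We shall construct a barrier.

Let $B(r)$ be the ball of radius $r$ about the apex. Let $W_r$ be the subgraph induced by $U$ and the dimers of $M$ meeting $B(r)$. By Berge's theorem, $M$ restricts to a maximum matching of $W_r$. By the Tutte--Berge formula \cite{LP}, there is a set $S_r$ such that $W_r\setminus S_r$ has $|S_r|+|U|$ odd components. Call a vertex \emph{marked} if it lies in $U$ or is matched to a vertex of $S_r$. Each odd component contains a marked vertex. By counting, no marked vertex lies in $S_r$, and no component contains two of them.

Let $S$ be a pointwise subsequential limit of the sets $S_r$, and define marked vertices from $S$ in the same way. The last two properties persist for $S$ and the components of $C_m\setminus S$. A finite component containing a marked vertex is odd. If $S$ were finite, only one component would be infinite. There would then be at least $|S|+|U|-1>|S|$ finite odd components, which is impossible since $C_m$ has a dimer configuration. So $\sigma(r)=|S\cap B(r)|$ tends to infinity.

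Fix $\ell$ larger than the edge lengths, and so large that every annulus of width $\ell$ far from the apex contains a cycle surrounding the apex. The partners of the vertices of $S\cap B(r)$ lie in $\sigma(r)$ distinct components. Take a surrounding cycle in $B(r+2\ell)\setminus B(r+\ell)$, and put $\delta=\sigma(r+2\ell)-\sigma(r)$. At most $\delta+1$ components meet this cycle. So we obtain a family $\XX$ of at least $\sigma(r)-\delta-1$ components lying inside it. They are finite and odd, exactly one dimer of $M$ leaves each of them, and their neighbours lie in $S\cap B(r+2\ell)$.

No edge of $\G$ is idle. Averaging finitely many lifted periodic configurations therefore gives edge weights $\mu(e)\ge\mu_0>0$ on $C_m$ which sum to one at each vertex. They satisfy $\mu(\partial X)\ge1$ for every finite odd set $X$, where $\partial X$ is the set of edges leaving $X$. Let $\mathcal O$ be the set of edges at $S\cap B(r)$ that do not lead to a member of $\XX$. Summing $\mu$ over the edges at each vertex of $S\cap B(r+2\ell)$ gives $\sum_{X\in\XX}\mu(\partial X)+\mu(\mathcal O)\le\sigma(r)+\delta$. Hence
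\begin{equation}\label{eq:excess}
\sum_{X\in\XX}\big(\mu(\partial X)-1\big)+\mu(\mathcal O)\le2\delta+1 .
\end{equation}
Call an edge at $S\cap B(r)$ \emph{good} if it leads to some $X\in\XX$ with $|\partial X|\le2/\mu_0$, and \emph{bad} otherwise. Such components have bounded size, because faces have bounded diameter. For the other members of $\XX$ we have $\mu(\partial X)-1\ge\mu_0|\partial X|/2$. So by \eqref{eq:excess} there are at most $C(\delta+1)$ bad edges.

Since $\sigma(r)=O(r^2)$, for any $k\ge2\ell$ and $\epsilon>0$ there are arbitrarily large $r$ with $\sigma(r+k)\le(1+\epsilon)\sigma(r-k)$. Take $\epsilon$ small in terms of $k$, and $r$ large. Then some vertex $v_k\in S\cap B(r-k)$ is at distance more than $k$ from the apex, from $U$, and from all bad edges. Identify the ball of radius $k$ about $v_k$ with a ball in $\G$ centred in a fixed fundamental domain. Let $k\to\infty$ along a subsequence on which $S$ and $M$ converge.

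We obtain a non-empty set $S_\infty\subset\G$ and a dimer configuration $M_\infty$ of $\G$. Every edge at $S_\infty$ leads to a component of $\G\setminus S_\infty$ of bounded size, which exactly one dimer of $M_\infty$ leaves. As $\G$ is connected, every component arises in this way. So $S_\infty$ is a barrier.
\end{proof}

By compactness, for each such $U$ there is a radius $R$ with the following property. Every matching which misses $U$ and covers $B(R)\setminus U$ has an augmenting path inside $B(R)$. Switching along this path covers two vertices of $U$. It changes the weight by a bounded factor, and it is a boundedly many-to-one operation.

Now take any regulator. A set $U'$ in \eqref{eq:expand} has an even number of vertices near each cone point. Removing them two at a time gives $Z(\G_n\setminus U')\le CZ_n$. This concludes the proof of Proposition \ref{p:bound}.\qed

\medskip

By Theorem \ref{t:zero}, all the results of Section \ref{s:analysis} hold with $V=0$. Theorem \ref{t:Szego} is then the case $c=0$ of Propositions \ref{p:invert} and \ref{p:inverse}. Proposition \ref{p:det}(i) gives
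\begin{equation}\label{eq:modulus}
|p_n(K)|=b_n\big(\vartheta(K)+o(1)\big),\qquad b_n=|d_n|^{1/2}.
\end{equation}

\section{Signs of the Pfaffians and homology classes}\label{s:signs}

\subsection{Twisting by orthogonal bundles}

Let $\nu\le1$. If $E$ is a real bundle with an orthogonal connection, then $A_n^\nabla$ is real and skew-symmetric in orthonormal frames. Let $p_n(K,\nabla)$ be its Pfaffian, divided by the Pfaffian of the same matrix with weights $1$ on $D_0$ and $0$ elsewhere. The denominator is $\pm1$. The quotient does not depend on the frames, is continuous in $\nabla$, and is multiplicative under direct sums. For the flat line bundle with holonomy $\phi\in H^1(\SI;\Z_2)$, it equals $p_n(K+\phi)$.

\begin{lemma}\label{l:signs}
For large $n$ there are $e\in\{0,1\}$, $\gamma\in H_1(\SI;\Z_2)$ and a sign $\varsigma$ such that
\[
\operatorname{sign}p_n(K)=\varsigma\,(-1)^{q^K(\gamma)}\Arf(q^K)^e\qquad\text{whenever }\vartheta(K)\ne0 .
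\]
If $\nu=1$, one can take $e=1$.
\end{lemma}

\begin{proof}
The functions $K\mapsto\pm(-1)^{q^K(\gamma)}$ are exactly the exponentials of the affine functions of $K$. By linear algebra over $\Z_2$, the first claim reduces to the following. Let $K_i=K_1+\phi_i$, for $i=1,\dots,N$, be distinct classes with $\vartheta(K_i)\neq0$. Suppose that $N$ is even, $\sum\phi_i=0$ and $\prod\Arf(q^{K_i})=1$. We must show that $\prod p_n(K_i)>0$.

Note that $N\ge4$. Let $E$ be the sum of the flat real line bundles with holonomies $\phi_i$. Then $w_1(E)=\sum\phi_i=0$. The Arf invariant is a quadratic function of $K$ whose polarization is the intersection form. So $\prod\Arf(q^{K_i})=(-1)^{\sum_{i<j}\phi_i\cdot\phi_j}$, and $w_2(E)=0$. Hence $E$ is trivial. As $SO(N)$ is connected, there is an orthonormal trivialization which is parallel near the cone points. In it the flat connection is $d+a$, with $a$ skew-symmetric and zero near these points.

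For $t\in\C$, the connection $\nabla_t=d+t\,a^{0,1}+\bar t\,a^{1,0}$ is orthogonal. It is nonsingular at $t=0$ and $t=1$. If $\nu=1$, the operators $\nabla_t^{0,1}$ on $\MM_1\otimes E$ form a holomorphic family of Fredholm operators of index zero, and the operators $\nabla_t^{1,0}$ are their conjugates. So the singular values of $t$ form a discrete set. If $\nu=0$ there are none. Join $0$ to $1$ by a path avoiding them. By Proposition \ref{p:invert}, $p_n(K_1,\nabla_t)$ does not vanish along this path for large $n$. So $\prod p_n(K_i)$ has the sign of $p_n(K_1)^N$, which is positive.

If $\nu=1$ and $\vartheta(K)\ne0$, then the spin bundle $\xi^K\otimes\LL_n$ has Arf invariant $1$. That invariant differs from $\Arf(q^K)$ by the exponential of an affine function of $K$. So $e$ can be changed at will.
\end{proof}

\begin{lemma}\label{l:ordered}
If $\nu=0$, then for large $n$ we have $e=0$ if and only if the model is ordered.
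\end{lemma}

\begin{proof}
We first show that $e$ does not depend on the surface. Take $\phi,\phi'$ with $\phi\cdot\phi'=1$. Let $E$ be the sum of the flat line bundles with holonomies $0,\phi,\phi',\phi+\phi'$. By Lemma \ref{l:signs}, $p_n(K,\nabla)$ has sign $(-1)^e$. The bundle $E$ is the orientable one of rank four with $w_2\ne0$. Every connection is nonsingular, so by Proposition \ref{p:invert} we may deform $\nabla$ without changing this sign. We make $(E,\nabla)$ trivial outside a small flat disc, and equal to a fixed model inside. We may also take $\pi_n$ to be a homothety on this disc.

In oriented frames we then have $A_n^\nabla=A_n^K\otimes1+W$. Here $W$ is supported in the disc, and is the same for all surfaces. Let $X$ be the restriction of $(A_n^K)^{-1}\otimes1$ to the disc. Expanding the Pfaffian gives
\[
p_n(K,\nabla)=p_n(K)^4\,\Psi(X),
\]
where the polynomial $\Psi$ depends only on $W$ and satisfies $\Psi(X)^2=\det(1+XW)$. By Proposition \ref{p:invert}, the matrix $(1+XW)^{-1}$, which is the restriction of $1-(A_n^\nabla)^{-1}W$, has polynomially bounded norm. Repeat the first step of the proof of Proposition \ref{p:inverse} with $\eta=1$ near the disc. Since $G$ decays exponentially, $X-G\otimes1$ is exponentially small in $n$. So $\Psi$ does not vanish on the segment from $X$ to $G\otimes1$, and the sign of $\Psi(X)$ is the same for all surfaces.

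We may therefore compute $e$ on the torus $\R^2/n\Z^2$, with $D_0$ lifted from $\G_1$. There $(-1)^e$ is the sign of the product $\Pi_n$ of the four numbers $p_n(K)$. By Fourier transform, $\Pi_n^2$ is the product of $P(k)$ over the points $k\in\frac\pi n\Z^2$ of the torus. Hence
\[
\Pi_n=\pm\,\Pi_1\prod P(k),
\]
as polynomials in the weights, the product being over the non-real pairs $\pm k$. Setting the weights to $1$ on $D_0$ and $0$ elsewhere shows that the sign is $+$. Moreover $P>0$, since $P$ has no zero and $P(0)$ is a square. Finally, write $Z$ and $Z_\beta$ for the partition functions of $\G_1$. Listing the four quadratic forms in \eqref{eq:Fourier} gives $\Pi_1=-\prod_\beta(Z-2Z_\beta)$. This is non-zero, and it is positive exactly when some $Z_\beta$ exceeds $Z/2$.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:homology} for $\nu\le1$}

Suppose that the model is ordered, so that $e=0$. Then $p_n(K)=\varsigma b_n\big((-1)^{q^K(\gamma)}+o(1)\big)$. By \eqref{eq:Fourier}, $Z_{n,\beta}=\varsigma b_n(\delta_{\beta\gamma}+o(1))$. This is Theorem \ref{t:homology}(i).

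In all other cases we have $e=1$. By \eqref{eq:Fourier}, \eqref{eq:modulus} and Lemma \ref{l:signs},
\[
\sum_\beta(-1)^{\beta\cdot\gamma}Z_{n,\beta}=2^{-g}\sum_{[K]}\Arf(q^K)(-1)^{q^K(\gamma)}p_n(K)=\varsigma\,2^{-g}b_n\Big(\sum_{[K]}\vartheta(K)+o(1)\Big).
\]
The left side is at most $Z_n$ in absolute value. Comparing with \eqref{eq:CR}, we get
\begin{equation}\label{eq:squeeze}
\sum_{[K]}\Arf(q^K)\,p_n(K)=2^gZ_n\ge\sum_{[K]}|p_n(K)|-o(b_n).
\end{equation}
Therefore $\Arf(q^K)\,p_n(K)=b_n(\vartheta(K)+o(1))$ for each $K$. This proves Theorem \ref{t:main}. Substituting in \eqref{eq:Fourier},
\begin{equation}\label{eq:law}
\frac{Z_{n,\beta}}{Z_n}=\frac{\sum_{[K]}(-1)^{q^K(\beta)}\Arf(q^K)\,\vartheta(K)}{2^g\sum_{[K]}\vartheta(K)}+o(1).
\end{equation}
For $\nu=0$ the right side is $4^{-g}+o(1)$, which is part (ii).

Let $\nu=1$. Both $q^K$ and the form of $\xi^K\otimes\LL_n$ are affine isomorphisms in $K$. So they differ by the intersection with a class $\beta_0$ that does not depend on $K$. Then $(-1)^{q^K(\beta_0)}\Arf(q^K)=1$ whenever $\vartheta(K)\ne0$. By \eqref{eq:law}, the class $\beta_0$ has probability $2^{-g}+o(1)$, so it contains a configuration. Take this configuration as $D_0$. The two forms then coincide, and \eqref{eq:law} is part (iii).\qed

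\subsection{Proof of Theorems \ref{t:main} and \ref{t:homology} for $\nu=2$}

Let $Z_{n,h}$ be the weight of the configurations with $h(D)=h$. The sign of the term of $D$ in the determinant depends only on $h(D)$, so
\[
\exp\Big(-\int_{\bar D}a_c\Big)\det B_n^c=\sum_{h\in H_n}\pm Z_{n,h}\exp\int_ha_c .
\]
After division by $d'_n$, this converges to $\Theta_1(c)$ by Proposition \ref{p:det}(iii). Pass to a subsequence along which the cosets $H_n$ converge. The convergence is locally uniform on $\C^{2g}$, so by Cauchy's estimates the Fourier coefficients converge in $\ell^1$. The coefficients of $\Theta_1$ are given by \eqref{eq:Poisson}. Hence
\[
\sum_{h\in H_n}\Big|\frac{Z_{n,h}}{|d'_n|}-\frac{e^{-\pi|h|^2/2}}{\sqrt{\det(2\im\Omega)}}\Big|\longrightarrow0 .
\]
This is Theorem \ref{t:homology}(iv). Summing over $h$ and using \eqref{eq:sumtheta}, we find that $2^gZ_n/|d'_n|\to\sum_{[K]}\vartheta(K)$. Evaluating $\Theta_1$ at half-integer points gives $|p_n(K)|/|d'_n|\to\vartheta(K)$. So \eqref{eq:squeeze} holds again, and Theorem \ref{t:main} follows as before.\qed

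\appendix

\section{A theta function identity}

Write $\Omega=X+iY$, and let $c_1$ and $c$ be real. For $k,m\in\Z^g$, put $T=k-2c_1''$ and $R=m+2c_1'$. Let $h=\sum_i(T_i\mathsf a_i-R_i\mathsf b_i)$. Then $\int_ha_c=2\pi i(T\cdot c'+R\cdot c'')$ and
\[
|h|^2=R\cdot YR+(T-XR)\cdot Y^{-1}(T-XR).
\]
We claim that the function $\Theta_1$ of \eqref{eq:Theta} satisfies
\begin{equation}\label{eq:Poisson}
\Theta_1(c)=\frac1{\sqrt{\det2Y}}\sum_{k,m}(-1)^{k\cdot m}\,e^{-\pi|h|^2/2}\exp\int_ha_c .
\end{equation}
To see this, multiply the two theta series, with summation indices $l$ and $l'$. Put $m=l+l'$ and $y=c'+(l-l')/2$. For fixed $m$, the vector $y$ runs over $c'+m/2+\Z^g$. We get
\[
\Theta_1(c)=\sum_me^{2\pi i(R\cdot c''-2c_1''\cdot c')-\frac\pi2R\cdot YR}\sum_ye^{-2\pi y\cdot Yy+2\pi i(XR+2c_1'')\cdot y}.
\]
Poisson summation in $y$ gives \eqref{eq:Poisson}.

Now let $c\in\{0,\frac12\}^{2g}$. Then $\theta[c_1-c]=e^{-4\pi i(c_1'+c')\cdot c''}\theta[c_1+c]$, and \eqref{eq:Poisson} becomes
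\[
|\theta[c_1+c]|^2=\frac1{\sqrt{\det2Y}}\sum_{k,m}(-1)^{(k+2c'')\cdot(m+2c')}\,e^{-\pi|h|^2/2}.
\]
For fixed $k$ and $m$, the signs sum to $2^g$ as $c$ varies. Therefore
\begin{equation}\label{eq:sumtheta}
\sum_{c\in\{0,\frac12\}^{2g}}|\theta[c_1+c]|^2=\frac{2^g}{\sqrt{\det2Y}}\sum_{k,m}e^{-\pi|h|^2/2}.
\end{equation}
The right side is a positive, continuous and periodic function of $c_1$.

\end{document}
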